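# Isogeny Directions in Transcendence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Apéry-type constructions bound rational approximations to special values of D-finite functions. Much less is known about approximation in degree $n$, which is measured by Mahler's exponent $w_n$. For elliptic constants, the available measures of algebraic independence give bounds quadratic in $n$. We transport a hypergeometric state along isogenies and prove
$$w_n(\alpha)\ll n(\log n)^3$$
for normalized complete elliptic integrals, for values of modular forms, and for the generating series of Apéry's numbers at algebraic points. This is optimal up to the logarithmic factor. The same argument gives $w_n\ll n^{3/2}(\log n)^{7/2}$ for $\Gamma(1/4)$ and $\Gamma(1/3)$.

## 1. Introduction

Apéry's proof for $\zeta(3)$ also gave an irrationality measure, and such measures have been refined ever since. Leibtag, Barkan, Kalisch, Weinbaum, Shalyt and Kaminer [1] organize the classical constructions as trajectories in conservative matrix fields (CMFs). An initial state fixes the constants, and a matrix cocycle moves it in many directions. Determinant methods have since lowered their bounds for $\mu(\zeta(2))$ and $\mu(\zeta(3))$ [2]. OpenAI has shown that $\mu(\pi)=2$ [3], by a method later adapted to periods with complex multiplication [4].

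These bounds concern rational approximation. The higher-order problem asks how small a linear form in $1,\alpha,\dots,\alpha^n$ can be as $n$ grows. Its exponent $w_n(\alpha)$ is at least $(n-1)/2$ for every transcendental $\alpha$, and equals $n$ for almost every real $\alpha$. It is classical that $w_n(e)=n$, and Feldman proved $w_n(\pi)\ll n\log n$; see [5].

For elliptic constants the situation is less satisfactory. Chudnovsky [6] proved that $K(k)/\pi$ and $E(k)/\pi$ are algebraically independent when $k^2\ne0,1$ is algebraic. Quantitative versions of this theorem [7, 8] give at best $w_n\ll n^2(\log n)^2$, both for these numbers and for $\Gamma(1/4)$. Reyssat's measure for $K(k)/\pi$ [9] is nearly linear in the degree. However, it has an extra factor $\log\log H$ in the height $H$, so it does not bound $w_n$.

Can these constants be brought to the same level as $\pi$? We show that the normalized integrals can, up to logarithms. As in [1], we keep the constants fixed and move the state by a cocycle. Our directions are isogenies of prime degree, and we use many of them at once.

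### 1.1 Main Results

The first result determines the order of growth of $w_n$ up to a logarithmic factor.

**Theorem 1.** *Let $\alpha\ne0$ be one of the following numbers.*

1. *$A\,K(k)/\pi+B\,E(k)/\pi$, where $A,B,k$ are algebraic and $k^2\neq0,1$.*
2. *$f(\tau)$, where $j(\tau)$ is algebraic and $f$ is a modular form of positive integral weight for a congruence subgroup, with algebraic Fourier coefficients.*
3. *The value of one of Apéry's series*
$$\sum_{i\ge0}x^i\sum_{k}\binom ik^2\binom{i+k}k,\qquad \sum_{i\ge0}x^i\sum_{k}\binom ik^2\binom{i+k}k^2$$
*at a nonzero algebraic point of its open disc of convergence.*

*Then $w_n(\alpha)\le C(\alpha)\,n(\log n)^3$ for all $n\ge2$.*

The second result lowers the exponent $2$ for Gamma values.

**Theorem 2.** *Let $\alpha=\pi^r\,\Gamma(1/4)^{t}$ or $\alpha=\pi^r\,\Gamma(1/3)^{t}$, with $(r,t)\in\mathbb Q^2\setminus\{(0,0)\}$. Then*
$$w_n(\alpha)\le C(\alpha)\,n^{3/2}(\log n)^{7/2}\qquad(n\ge2).$$

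The method also shows that irrationality measures of powers grow sublinearly.

**Theorem 3.** *If $\alpha$ is a real number as in Theorem 1(1), then $\mu(\alpha^a)\le C(\alpha)\sqrt a\,(\log a)^3$ for all integers $a\ge2$.*

These numbers were already known to be transcendental, so the advance is quantitative. We obtain no new result on zeta values. We also fall short of the bound $w_n\ll n$, which would make these constants $S$-numbers in Mahler's classification.

Several ingredients are borrowed. The auxiliary polynomial is a graded Padé approximant in the sense of the Chudnovskys [10]. Isogenous points near the cusp were used by Barré-Sirieix, Diaz, Gramain and Philibert [11]. The zero estimate is Shidlovskii's lemma at several points, as in Bertrand–Beukers [12].

### 1.2 Paper Structure

Section 2 recalls the Diophantine tools. Section 3 describes the elliptic state and its isogeny cocycle. Section 4 proves a general approximation theorem, and Section 5 deduces Theorems 1–3. Section 6 discusses the limits of the method.

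## 2. Preliminaries

### 2.1 Diophantine Approximations

Write $H(P)$ for the largest absolute value of a coefficient of a polynomial $P$, and $|P|$ for the sum of these absolute values. For algebraic $\xi$, let $h(\xi)$ be the absolute logarithmic height and $\mathrm M(\xi)=e^{\deg(\xi)h(\xi)}$ the Mahler measure.

**Definition 2.1 (Mahler's exponent).** For transcendental $\alpha$, $w_n(\alpha)$ is the supremum of the $w$ such that $|P(\alpha)|\le H(P)^{-w}$ for infinitely many $P\in\mathbb Z[X]$ of degree at most $n$. For real $\alpha$ one has $\mu(\alpha)=w_1(\alpha)+1$.

We use two standard facts [5, Chapter 3].

**(F1)** If $|\alpha-\xi|\ge \mathrm M(\xi)^{-\nu}$ for all $\xi$ of degree at most $n$ and sufficiently large Mahler measure, then $w_n(\alpha)\le\nu+n$.

**(F2)** If $\alpha'$ is transcendental and algebraic over $\mathbb Q(\alpha)$, there is an integer $C$ such that $w_n(\alpha')\le C(1+w_{Cn}(\alpha))$ for all $n$.

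### 2.2 Heights

**Liouville's inequality.** Let $\Phi\in\mathbb Z[X_1,\dots,X_r]$ have degree at most $d_i$ in $X_i$, and let $\beta_1,\dots,\beta_r$ lie in a number field of degree $\delta$. If $\Phi(\beta)\neq0$, then
$$\log|\Phi(\beta)|\ge-\delta\Bigl(\log|\Phi|+\sum_i d_i\,h(\beta_i)\Bigr).$$

**Siegel's lemma** [13, Theorem 2.9.19]. Consider $e$ homogeneous linear equations in $U>\delta e$ unknowns over a number field of degree $\delta$. Suppose each row has absolute logarithmic projective height at most $h$. Then there is a nonzero solution $z\in\mathbb Z^U$ with
$$\log\max_i|z_i|\le\frac{\delta e}{U-\delta e}\,(h+\log U).$$

## 3. The Elliptic State and Its Isogeny Cocycle

### 3.1 The State and the Dual System

Put $\Delta=\lambda(1-\lambda)$ and $F(\lambda)={}_2F_1(\tfrac12,\tfrac12;1;\lambda)$. Our state is the column
$$\boxed{\;s=\begin{pmatrix}s_1\\ s_2\end{pmatrix}=\begin{pmatrix}F\\ \Delta F'\end{pmatrix},\qquad \Delta\frac{ds}{d\lambda}=\mathcal A\,s,\qquad \mathcal A=\begin{pmatrix}0&1\\ \Delta/4&0\end{pmatrix}.\;}$$
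Its expansions at $0$ are
$$s_1=\sum_{i\ge0}\binom{2i}{i}^2\Bigl(\frac{\lambda}{16}\Bigr)^i,\qquad s_2=\sum_{i\ge0}\frac4{i+1}\binom{2i}{i}^2\Bigl(\frac\lambda{16}\Bigr)^{i+1}.$$
Thus $s_1$, $s_2$ and $1/s_1$ lie in $\mathbb Z[[\lambda/16]]$. All three are holomorphic on $|\lambda|\le\frac12$, where $|s_1-1|\le\frac14$.

A *dual solution* is a row $c(\lambda)$ with $\Delta\,dc/d\lambda=-c\,\mathcal A$. For such a row, $c\cdot s$ is constant. Since $\mathcal A$ has trace zero, the determinant of two dual solutions is also constant. The monodromy group is that of Legendre's equation. It contains two noncommuting unipotent elements, so it is Zariski dense in $\mathrm{SL}_2$.

Let $\lambda(\tau)\sim16e^{i\pi\tau}$ be the modular lambda function. The state extends to a holomorphic function $s[\tau]$ on the upper half-plane, equal to the series $s(\lambda(\tau))$ when $\operatorname{Im}\tau$ is large. Classically [14],
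$$s_1[\tau]=\vartheta_3(\tau)^2\ne0,\qquad \frac{d\lambda}{d\tau}=i\pi\Delta s_1^2,\qquad \frac{2K}\pi=s_1,\qquad\frac{2E}\pi=(1-\lambda)s_1+2s_2. \tag{1}$$
When $\lambda(\tau)$ is algebraic, $s_1[\tau]$ and $s_2[\tau]$ are algebraically independent by Chudnovsky's theorem [6].

### 3.2 Taylor Coefficients

For $x\ne0,1$ and a row $c$, let $c_x(t)$ be the dual solution with value $c$ at $\lambda=x$, written in the coordinate $\lambda=x+\Delta(x)t$. Below, $c$ and $c'$ denote two independent row variables.

**Lemma 3.1 (Integer normalization).** *Let $N,M\ge1$. Let $P\in\mathbb Z[\lambda,c,c']$ have degree at most $N$ in $\lambda$ and total degree at most $M$ in $(c,c')$. Write*
$$P\bigl(x+\Delta(x)t,\;c_x(t),\;c'_x(t)\bigr)=\sum_{j\ge0}\Phi_j(x,c,c')\,t^j .$$
*Each $\Phi_j$ is a polynomial over $\mathbb Q$. For $j<N$ it has degree at most $3N$ in $x$ and at most $M$ in $(c,c')$, and $|\Phi_j|\le28^N4^M|P|$. These $N$ polynomials have a common denominator $D$ with $\log D\le C_0N(1+\log M)$, where $C_0$ is absolute.*

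*Proof.* Repeated differentiation gives $c_x(t)=c\sum_jB_j(x)t^j$, where $B_0=I$ and
$$(j+1)B_{j+1}=\Delta \frac{dB_j}{d\lambda}-j\frac{d\Delta}{d\lambda}B_j-\mathcal A B_j .$$
By induction, $B_j$ is a polynomial matrix of degree at most $2j$, and the absolute values of all its coefficients sum to at most $2\cdot7^j$. The degree bounds follow. Evaluating the majorant series at $t=1/14$ gives $|\Phi_j|\le14^j2^N4^M|P|$.

Let $D_j$ be the least common denominator of $B_0,\dots,B_j$. By the Chudnovskys' theorem ([10]; [15, Chapter VI]), the denominators of these normalized derivative matrices grow at most exponentially for any system with a solution whose entries are $G$-functions linearly independent over $\mathbb Q(\lambda)$. This applies to $s$. The dual solutions are the rows $(y_2,-y_1)$ with $y$ a solution of the original system, so $\log D_j\le C_0j$.

Each term of $\Phi_j$ contains at most $M$ entries of matrices $B_{j_1},B_{j_2},\dots$, where $j_1\ge j_2\ge\cdots$ and $\sum j_i<N$. Hence $j_i\le N/i$, and we may take $D=\prod_{i\le M}D_{\lfloor N/i\rfloor}$. ∎

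### 3.3 The Isogeny Cocycle

Fix $\tau$ with $\lambda(\tau)$ algebraic, and two linearly independent rows $u,u'\in\overline{\mathbb Q}^2$. Put
$$L=u\cdot s[\tau],\qquad L'=u'\cdot s[\tau],\qquad g=\operatorname{Im}\tau .$$
Then $L$ and $L'$ are algebraically independent. From now on, $C$ denotes positive constants depending only on $\tau,u,u'$.

**Lemma 3.2 (Transport of the constants).** *For each sufficiently large prime $p$, put $x_p=\lambda(p\tau)$. There are rows $u_p,u_p'$ with the following properties.*

1. *$u_p\cdot s(x_p)=L$, $\;u'_p\cdot s(x_p)=L'$, and $\det(u_p,u_p')=p\det(u,u')$.*
2. *The number $x_p$ and the entries of $u_p,u_p'$ lie in a number field $\mathbb K_p$ of degree at most $Cp$.*
3. *$h(x_p)\le C\log p$.*
4. *$0<4|x_p|\le e^{-gp}\le\frac12$, and the $x_p$ are distinct.*

*Proof.* First let $\tau$ vary. Put $\lambda_p=\lambda(p\tau)$ and $m_p=s_1[\tau]/s_1[p\tau]$. The modular equation [14, Chapter 4] shows that $\lambda_p$ has degree at most $p+1$ over $\mathbb Q(\lambda)$. By (1),
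$$m_p^2=\frac{p\,\Delta(\lambda_p)}{\Delta(\lambda)\,d\lambda_p/d\lambda}.$$
Hence the field $\mathcal F=\mathbb Q(\lambda,\lambda_p,m_p)$ has degree at most $2(p+1)$ over $\mathbb Q(\lambda)$. Differentiating $s_1[\tau]=m_p\,s_1[p\tau]$ gives
$$s[\tau]=G_p(\tau)\,s[p\tau],\qquad G_p=\begin{pmatrix}m_p&0\\ \Delta\,dm_p/d\lambda&p/m_p\end{pmatrix},\qquad\det G_p=p .$$
The entries of $G_p$ lie in $\mathcal F$ and are holomorphic on the upper half-plane.

Evaluation at the fixed $\tau$ defines a place of $\mathcal F$. Its residue field has degree at most $2(p+1)$ over $\mathbb Q(\lambda(\tau))$. Taking $u_p=uG_p(\tau)$ and $u_p'=u'G_p(\tau)$ proves the first two claims.

The invariants $j(\tau)$ and $j(p\tau)$ belong to $p$-isogenous curves, so their heights differ by at most $12\log p+10$ [16, Theorem 1.1]. Since $j$ is a rational function of degree $6$ in $\lambda$, the third claim follows. The last one follows from $x_p\sim16e^{i\pi p\tau}$. ∎

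The matrices $G_p$ play the role of the shift matrices of a CMF. Their entries are algebraic, and the resulting Galois conjugates supply many additional points.

**Lemma 3.3 (Counting conjugates).** *Let $X$ be sufficiently large and let $\mathcal P$ be a set of primes in $[X,2X]$. Let $\Omega$ be the set of all conjugates over $\mathbb Q$ of the numbers $x_p$, $p\in\mathcal P$. Then*
$$|\Omega|\ge\frac{|\mathcal P|\,X}{C\log X}.$$

*Proof.* For algebraic $x\neq0$, the sum of $\log^+|1/z|$ over the conjugates $z$ of $x$ is at most $\deg(x)h(x)$. Summing over the Galois orbits in $\Omega$ gives
$$|\mathcal P|\,gX\le\sum_{z\in\Omega}\log^+|1/z|\le\sum_{z\in\Omega}h(z)\le C\,|\Omega|\log X. \qquad∎$$

### 3.4 A Zero Estimate

Let $V\subset\mathbb Q[c,c']$ be the sum of the spaces of bihomogeneous polynomials of finitely many given bidegrees. Put $\rho=\dim V$.

**Lemma 3.4 (Nonvanishing).** *Let $P\in\mathbb Q[\lambda]\otimes V$ be nonzero, of degree at most $N$ in $\lambda$, where $N\ge3\rho$. Let $\Omega\subset\mathbb C\setminus\{0,1\}$. Suppose that for each $x\in\Omega$ there are dual solutions near $x$ such that $\varphi=P(\lambda,c(\lambda),c'(\lambda))$ vanishes at $x$ to finite order at least $N$. Then $|\Omega|\le2\rho$.*

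*Proof.* Let $\mathcal D$ be the derivation with $\mathcal D\lambda=\Delta$, $\mathcal Dc=-c\mathcal A$ and $\mathcal Dc'=-c'\mathcal A$. It preserves $\mathbb Q[\lambda]\otimes V$ and raises the degree in $\lambda$ by at most $2$.

Let $r\le\rho$ be maximal such that $P,\mathcal DP,\dots,\mathcal D^{r-1}P$ are linearly independent over $\mathbb Q(\lambda)$. Their coordinate matrix has a nonzero $r\times r$ minor $W(\lambda)$, and $\deg W\le\rho(N+\rho)$.

Fix $x\in\Omega$ and put $\mathcal O=\mathbb C[[\lambda-x]]$. Intersect $\mathcal O\otimes V$ with the span of the $\mathcal D^iP$ over the fraction field of $\mathcal O$. The result is a free $\mathcal O$-module of rank $r$, stable under $\mathcal D$. Since $\Delta$ is a unit in $\mathcal O$, this module has a basis $e_1,\dots,e_r$ with $\mathcal De_i=0$.

Each $e_i$ takes a constant value on the given pair of dual solutions. These constants are not all zero, because $\varphi\ne0$. After a constant change of basis they are $1,0,\dots,0$. Then $P=\sum_i\varphi_ie_i$ with $\varphi_i\in\mathcal O$ and $\varphi_1=\varphi$, and
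$$P\wedge\dots\wedge\mathcal D^{r-1}P=\det\bigl((\Delta\partial_\lambda)^{k}\varphi_i\bigr)_{0\le k<r,\;1\le i\le r}\;e_1\wedge\dots\wedge e_r .$$
The determinant vanishes at $x$ to order at least $N-\rho$, and hence so does $W$. Therefore $|\Omega|(N-\rho)\le\rho(N+\rho)$, which gives the claim. ∎

## 4. Proving the Transcendence Measure Using Isogenies

All three main results follow from one statement.

**Theorem 4.** *Let $a\ge1$, $n\ge1$ and $b$ be integers, and put*
$$\boxed{\;\alpha=L^aL'^{\,b},\qquad \ell=\bigl\lceil\log\bigl(3na(1+|b|)\bigr)\bigr\rceil,\qquad \nu=C\,n\,\ell^3\sqrt{a\,(1+|b|\,n\ell)}\;}$$
*for a suitable $C=C(\tau,u,u')$. For all $w$ sufficiently large in terms of these data, every algebraic $\xi$ with $\deg\xi\le n$ and $\log \mathrm M(\xi)\le w$ satisfies*
$$|\alpha-\xi|\ge e^{-\nu w}.$$

### 4.1 The proof scheme

Suppose $\xi$ is too close to $\alpha$. We construct an integer polynomial that vanishes to high order at $\lambda=0$ along the hypersurface $(c\cdot s)^a(c'\cdot s)^b=\xi$. By Lemma 3.2, every point $(x_p,u_p,u'_p)$ lies very near this hypersurface.

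At such a point, Liouville's inequality costs a factor $p$, the degree of $\mathbb K_p$. The closeness of $x_p$ to $0$ gains the same factor. So the polynomial vanishes to high order at all these points and at their conjugates. The primes near $X$ give about $X^2$ conjugates, up to logarithms, which contradicts Lemma 3.4.

The number $\xi$ appears only in the linear system, so its degree never multiplies the cost in Liouville's inequality. This is the source of the saving.

### 4.2 Proof of Theorem 4

Let $B\ge16$ be a large integer, chosen in terms of $\tau,u,u'$ only. Set
$$m=4B^2n\ell,\qquad \kappa=(am+1)(|b|m+1),\qquad M=(a+|b|)m,$$
$$X=B^2\ell\,\lceil\sqrt{m\kappa}\,\rceil,\qquad N=\lceil Bw\rceil,\qquad T=B\ell N .$$
Then
$$\log(XM)\le C\ell\log B. \tag{2}$$
Only $N$ and $T$ depend on $w$. Constants implied by $O(\cdot)$ may depend on everything except $w$ and $\xi$.

We assume that
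$$|\alpha-\xi|\le e^{-gXT} \tag{3}$$
and derive a contradiction for large $w$.

**The auxiliary polynomial.** Put $b_0=m\max(0,-b)$. For $0\le k\le m$, let $V_k$ be the space of polynomials homogeneous of degree $ak$ in $c$ and of degree $bk+b_0$ in $c'$. Put $V=\bigoplus_kV_k$ and $\rho=\dim V$.

Each $V_k$ has dimension at most $\kappa$. When $m/4\le k\le3m/4$, its dimension is at least $\kappa/16$. Hence
$$m\kappa/32\le\rho\le2m\kappa. \tag{4}$$

The rows $c$ with $c\cdot s(\lambda)=1$ are parametrized by
$$\gamma(\lambda,y)=\Bigl(\frac{1-y\,s_2(\lambda)}{s_1(\lambda)},\;y\Bigr).$$
For $P=\sum_kP_k$ with $P_k\in\mathbb Q[\lambda]\otimes V_k$, define
$$R(\lambda,y,y';Z)=\sum_{k=0}^mZ^k\,P_k\bigl(\lambda,\gamma(\lambda,y),\gamma(\lambda,y')\bigr).$$

**Lemma 4.1.** *For large $w$ there is a nonzero $P$ with integer coefficients, of degree at most $N$ in $\lambda$, such that*
$$R(\lambda,y,y';\xi)\equiv0\pmod{\lambda^T},\qquad\log|P|\le129\,T/B .$$

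*Proof.* The series $R$ has degree at most $am$ in $y$ and at most $|b|m$ in $y'$. We therefore have $e=\kappa T$ equations over $\mathbb Q(\xi)$ in $U=(N+1)\rho$ unknowns. Put $\delta=\deg\xi\le n$. By (4),
$$\frac{\delta e}{U}\le\frac{32\,\delta T}{Nm}=\frac{8\delta}{Bn}\le\frac12 .$$

Each coefficient of the system has the form $\xi^kr$ with $k\le m$. By Section 3.1 and Cauchy's inequality on $|\lambda|=\frac12$, we have $16^Tr\in\mathbb Z$ and $|r|=O(2^T)$. So each row has height at most $m\,h(\xi)+T\log32+O(1)$.

For large $w$, Siegel's lemma gives a solution with
$$\log H(P)\le\frac{16\delta}{Bn}\bigl(m\,h(\xi)+4T\bigr)\le64B\ell w+\frac{64T}B\le\frac{128T}B .$$
Here we used $\delta h(\xi)\le w$ and $T\ge B^2\ell w$. Finally, $|P|\le U\,H(P)$ and $U=O(T)$. ∎

Fix this $P$, and let $\Phi_j$ be as in Lemma 3.1. For a prime $p\in[X,2X]$, put
$$\beta_{p,j}=\Phi_j(x_p,u_p,u_p')\in\mathbb K_p,\qquad\varphi_p(t)=\sum_{j\ge0}\beta_{p,j}t^j .$$
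Since $X\ge B^2$, Lemmas 3.2 and 3.3 apply when $B$ is large.

**The rate of convergence.**

**Lemma 4.2.** *If $B$ and then $w$ are large, then $\log|\beta_{p,j}|\le-gXT/2$ for all $j<N$.*

*Proof.* For $|t|\le\frac14$, the point $\lambda=x_p+\Delta(x_p)t$ satisfies $0<|\lambda|\le2|x_p|\le\frac14$. Let $c(t)$ and $c'(t)$ be the dual solutions starting from $u_p$ and $u_p'$. On this disc they are holomorphic and $O(1)$.

By Lemma 3.2, $c\cdot s=L$ and $c'\cdot s=L'$. Hence $c=L\,\gamma(\lambda,y)$ and $c'=L'\gamma(\lambda,y')$, where $y=c_2/L$ and $y'=c'_2/L'$ are $O(1)$. Homogeneity gives
$$\varphi_p(t)=L'^{\,b_0}\,R(\lambda,y,y';\alpha).$$

Now fix $y$ and $y'$. The function $\lambda\mapsto R(\lambda,y,y';\xi)$ is $O(|P|)$ on $|\lambda|\le\frac12$ and vanishes to order at least $T$ at $0$. By Schwarz's lemma it is $O\bigl(|P|(4|x_p|)^T\bigr)$ at our point. Replacing $\xi$ by $\alpha$ changes it by $O(|P|\,|\alpha-\xi|)$.

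By (3) and Lemma 3.2, $\varphi_p(t)=O(|P|e^{-gXT})$ on the disc. Cauchy's inequality now gives
$$\log|\beta_{p,j}|\le-gXT+\frac{129T}{B}+N\log4+O(1),$$
which implies the claim. ∎

**Controlling the arithmetic growth.**

**Lemma 4.3.** *If $B$ and then $w$ are large, then $\beta_{p,j}=0$ for all $j<N$ and all primes $p\in[X,2X]$.*

*Proof.* Suppose $\beta_{p,j}\ne0$. Apply Liouville's inequality to the integer polynomial $D\Phi_j$ of Lemma 3.1, in the field $\mathbb K_p$. The heights of $u_p$ and $u_p'$ contribute only $O(1)$. For large $w$ we obtain
$$\log|\beta_{p,j}|\ge-CX\bigl(\log|P|+N\log(XM)\bigr)\ge-CXT\,\frac{\log B}{B}.$$
The last step uses Lemma 4.1, (2) and $N\ell=T/B$. The constant $C$ does not depend on $B$, so this contradicts Lemma 4.2 when $B$ is large. ∎

**Nonvanishing.**

**Lemma 4.4.** *At most $\sqrt\kappa$ primes $p\in[X,2X]$ have $\varphi_p\equiv0$.*

*Proof.* Suppose $\varphi_p\equiv0$. By analytic continuation, for each $\lambda\ne0,1$ the polynomial $P(\lambda,\cdot,\cdot)$ vanishes on a monodromy orbit of pairs of rows with determinant $p\det(u,u')\neq0$. This orbit is Zariski dense among all pairs with that determinant. So $P$ is divisible by the irreducible polynomial
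$$\det(c,c')-p\det(u,u').$$
Distinct primes give distinct factors, each of degree one in $c$ and of degree one in $c'$. Their number is at most $\min(am,|b|m)\le\sqrt\kappa$. ∎

**The approximation exponent.** By Chebyshev's bound and (2), the number of primes in $[X,2X]$ is at least
$$\frac{X}{C\log X}\ge\frac{B^2\sqrt{m\kappa}}{C\log B}.$$
For large $B$, Lemma 4.4 shows that at least half of them have $\varphi_p\not\equiv0$. Let $\mathcal P$ be the set of these primes, and let $\Omega$ be as in Lemma 3.3. Then, for large $B$,
$$|\Omega|\ge\frac{X^2}{C(\log X)^2}\ge\frac{B^4\,m\kappa}{C(\log B)^2}>4m\kappa\ge2\rho. \tag{5}$$

Take $x\in\Omega$, and write $x=\sigma(x_p)$ for some $p\in\mathcal P$ and some embedding $\sigma$ of $\mathbb K_p$. Consider the dual solutions with values $\sigma(u_p)$ and $\sigma(u'_p)$ at $x$. Since the $\Phi_j$ have rational coefficients, the Taylor coefficients of $P$ along these solutions are $\sigma(\beta_{p,j})$. They vanish for $j<N$ by Lemma 4.3, and they are not all zero.

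For large $w$ we have $N\ge3\rho$, so Lemma 3.4 gives $|\Omega|\le2\rho$. This contradicts (5).

Thus (3) is false. With $B$ now fixed,
$$gXT\le C\ell^2\sqrt{m\kappa}\;w\le C\,n\ell^3\sqrt{a(1+|b|n\ell)}\;w,$$
and Theorem 4 follows. ∎

## 5. Implications: Apéry's Series and Gamma Values

### 5.1 Proof of Theorems 1 and 3

Let $\alpha$ be as in Theorem 1(1). By (1), $\alpha=u\cdot s[\tau]$ for a nonzero algebraic row $u$ and a point $\tau$ with $\lambda(\tau)=k^2$. Choose any algebraic row $u'$ independent of $u$.

Theorem 4 with $(a,b)=(1,0)$, followed by (F1), gives $w_n(\alpha)\ll n(\log n)^3$. Taking instead $n=1$, $b=0$ and arbitrary $a$ gives Theorem 3.

For Theorem 1(2), let $f$ have weight $r$. The quotient $f/s_1^r$ is a modular function with algebraic Fourier coefficients, so it is algebraic over $\overline{\mathbb Q}(\lambda)$. It is finite at $\tau$, and $\lambda(\tau)$ is algebraic, so its value at $\tau$ is algebraic. Hence $f(\tau)$ is a nonzero algebraic multiple of $s_1[\tau]^r$, and (F2) applies.

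For Theorem 1(3), we use Beukers' parametrizations [17]. After substituting for $x$ a Hauptmodul with rational Fourier coefficients, the two series become modular forms of weights $1$ and $2$, for $\Gamma_1(5)$ and $\Gamma_1(6)$ respectively. The punctured disc of convergence contains no cusp. So the value at a nonzero algebraic point of the disc is $f(\tau)$ with $j(\tau)$ algebraic, and the previous case applies. ∎

**Remark 5.1.** By Gauss's formula and (F2), the same bound holds for the arithmetic–geometric mean of two distinct positive algebraic numbers.

### 5.2 Proof of Theorem 2

Take $\tau=i\sqrt d$ with $d=1$ or $d=3$. Legendre's relation and complex multiplication [14, Chapter 5] give an algebraic number $\beta_d$ such that
$$\frac1\pi=LL',\qquad L=s_1[\tau],\qquad L'=\beta_d\,s_1[\tau]+2\sqrt d\,s_2[\tau].$$
The classical evaluations of $K$ at these two points give
$$\Gamma(1/4)^4=4\pi^3L^2=\frac4{L\,L'^3}\quad(d=1),\qquad \Gamma(1/3)^3\in\overline{\mathbb Q}^\times\cdot\pi^2L=\overline{\mathbb Q}^\times\cdot\frac1{L\,L'^2}\quad(d=3).$$

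So a nonzero integer power of $\alpha$ is an algebraic multiple of $L^aL'^{\,b}$, with $(a,b)\ne(0,0)$. After inverting, and exchanging $L$ with $L'$ if needed, we may assume $a\ge1$. For fixed $a$ and $b$, Theorem 4 gives $\nu\ll n^{3/2}(\log n)^{7/2}$. The result follows from (F1) and (F2). ∎

## 6. Discussion and Outlook

### 6.1 Improving the Method

The logarithmic factors come from the height of $x_p$, the denominators in Lemma 3.1, and the restriction to primes. The height of an isogenous curve really does grow with the degree of the isogeny. Reaching $w_n\ll n$ therefore seems to need another idea.

The exponent $3/2$ comes from a dimension count. Two dual solutions require a space $V$ of dimension about $n^3$, while the isogenies supply only about $X^2$ points.

### 6.2 Higher-Order Constants

The proof needs the same constant to recur at many algebraic points close to a cusp. In Apéry's system, $\zeta(3)$ enters through an Eichler integral. We know no formula expressing its value at $p\tau$ algebraically in terms of the state at $\tau$. An analogue of Lemma 3.2 for such extensions is the missing step towards odd zeta values.
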